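\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\oF}{\overline{\F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Pa}{{\mathbb{P}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\trdeg}{\mathrm{trdeg}\,}
\newcommand{\Ah}{{\mathcal A}}
\newcommand{\Ch}{{\mathcal C}}
\newcommand{\Eh}{{\mathcal E}}
\newcommand{\Gh}{{\mathcal G}}
\newcommand{\Lh}{{\mathcal L}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\Vh}{{\mathcal V}}
\newcommand{\Xh}{{\mathcal X}}
\newcommand{\Yh}{{\mathcal Y}}
\newcommand{\Zh}{{\mathcal Z}}
\newcommand{\eX}{{\mathfrak X}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
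\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newenvironment{rem}{\medskip\noindent {\bf Remark}}{\medskip}
\newenvironment{proof}{\noindent {\bf Proof}}{\mbox{}\hfill$\Box$\medskip}

\begin{document}
\title{The Kodaira problem in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A compact K\"ahler surface need not be algebraic, but Kodaira proved that it becomes projective after an arbitrarily small deformation \cite{Kod}. The same is true for threefolds by work of Lin \cite{Lin}. Voisin found counterexamples in every dimension at least four \cite{Vo}.

We study the corresponding problem in mixed characteristic. Here the role of K\"ahler manifolds is played by smooth proper rigid spaces with projective reduction, cf.\ \cite{Li}, \cite{HL}. If such a space has a smooth formal model with projective special fibre $X$, it is natural to regard the other liftings of $X$ as its small deformations. Kodaira's problem then reads as follows. {\it If a smooth projective variety in characteristic $p$ lifts to characteristic zero as a formal scheme, does it also have an algebraic lifting?}

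The answer is positive for curves, for K3 surfaces \cite{De} and for abelian varieties \cite{NO}. Serre's example of a non-liftable variety \cite{Se2} has no bearing on the problem, because it does not even lift formally.

We prove that the answer is negative already for surfaces, the smallest possible dimension. In characteristics $2$ and $3$ we construct a surface of Kodaira dimension one which lifts formally, although no smooth projective surface birational to it has an algebraic lifting over any base (theorem \ref{tsurf}). Thus Kodaira's theorem has no analogue in mixed characteristic. These surfaces need a ground field of large transcendence degree, and we do not decide the case of surfaces in characteristic $p \ge 5$.

From dimension three on there is no restriction of this kind. For every prime $p$ and every dimension at least three we give a variety over $\oF_p$ which lifts formally to the Witt ring and has no algebraic lifting (theorem \ref{tthree}). So the analogue of Lin's theorem fails in all characteristics.

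Finally, for every $p$ there is a smooth proper rigid space over $\C_p$ with smooth projective reduction whose fundamental group is not the profinite completion of a finitely generated group (theorem \ref{tpi}). In particular this group does not come from a compact K\"ahler manifold.

The first two results have a common source. Over a curve, torsors under a smooth commutative group scheme lift formally without obstruction. An algebraic lifting, on the other hand, requires a torsor {\it of finite order} in characteristic zero. In Kodaira's treatment of elliptic surfaces the classes of finite order are dense in the relevant parameter space. In characteristic $p$ they can move in continuous families, and we show that a given member need not be the reduction of a class of finite order, even if the curve and the group are allowed to vary.

The closest earlier work is Petrov's \cite{Pe}. He used formal liftings of abelian varieties with automorphisms to construct rigid spaces with projective reduction which violate Hodge symmetry in degree three. Such an asymmetry can itself serve as an obstruction to algebraic lifting. It cannot occur for surfaces, by \cite{HL} and Serre duality, and it does not occur for the varieties of theorem \ref{tthree}. We know of no earlier counterexample in dimension two, nor of one in dimension three for all $p$.

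Several further ideas are borrowed. Continuous families of torsors in characteristic $p$ appear in Artin's work on supersingular K3 surfaces \cite{Ar2}. Fields of definition were used by Oort to obstruct liftings with complex multiplication \cite{Oo}. Forcing an endomorphism to deform by blowing up its graph is Voisin's device \cite{Vo}; for blow-ups in lifting problems see also \cite{LS}. Theorem \ref{tpi} combines Petrov's way of lifting with the rationality obstruction of Esnault, Srinivas and Stix \cite{ESS}.

The paper is arranged as follows. Section 2 contains generalities on liftings, and bounds the number of moduli of a non-ruled variety by the number of moduli of any algebraic lifting. In section 3 we construct a family of quasi-elliptic surfaces and lift all its members formally. In section 4 we show that the general member has too many moduli to lift algebraically. Section 5 treats threefolds by means of a bound for the torsion in the group of extensions of two elliptic curves with supersingular reduction. Section 6 deals with fundamental groups, and section 7 lists what remains open.

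\section{Formal and algebraic liftings}

Throughout, $k$ is an algebraically closed field of characteristic $p > 0$ and $W = W(k)$ is its Witt ring. Transcendence degrees are taken over the prime field unless another field is indicated. Cohomology of group schemes is \'etale cohomology. If $R$ is a discrete valuation ring with maximal ideal $\mathfrak{m}$, we put $R_n = R/\mathfrak{m}^{n+1}$, and an index $n$ denotes base change to $R_n$.

\begin{defn} \label{dlift}
Let $X$ be a smooth projective variety over $k$.\\
{\bf a} A formal lifting of $X$ is a compatible system of flat liftings $X_n$ over the rings $R_n$, where $R$ is a complete discrete valuation ring of characteristic zero with residue field $k$.\\
{\bf b} An algebraic lifting of $X$ is a smooth proper algebraic space $\Yh \to S$, where $S$ is an integral scheme with function field of characteristic zero, such that some geometric fibre is isomorphic to $X_{k'}$ for an algebraically closed extension $k'$ of $k$.
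\end{defn}

Part {\bf b} is deliberately generous, since we are going to prove non-existence. By the usual limit arguments one may always assume that $S$ is affine and of finite type over $\Z$. Alternatively, after dominating a local ring of such an $S$ and enlarging $k'$, one may assume that $S$ is the spectrum of a complete discrete valuation ring with residue field $k'$.

We use two facts on algebraic spaces without further mention \cite{Kn}. A smooth proper algebraic space of dimension two over an algebraically closed field is a projective scheme, and a nilpotent thickening of a scheme is a scheme.

Our formal liftings come from the next two lemmas, both of which are standard.

\begin{lemma} \label{ltors}
Let $R$ be as in definition \ref{dlift} {\bf a}, let $\Ch$ be a smooth proper curve over $R$ and let $\Gh$ be a smooth commutative group scheme over $\Ch$. Every $\Gh_0$-torsor over $\Ch_0$ lifts to a compatible system of $\Gh_n$-torsors over the curves $\Ch_n$.
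\end{lemma}

\begin{proof}
On the \'etale site of $\Ch_0$ the map $\Gh_{n+1} \to \Gh_n$ is surjective with kernel $\Lie \Gh_0$. The obstructions therefore lie in $H^2 (\Ch_0 , \Lie \Gh_0) = 0$.
\end{proof}

\begin{lemma} \label{lend}
Let $A$ be an abelian variety over $k$ with an action of a ring $\Lambda$. If $\Lambda \otimes W$ is a finite product of matrix algebras over $W$, then $A$ lifts together with this action to a formal abelian scheme over $W$.
\end{lemma}

\begin{proof}
By the theorems of Serre--Tate and Grothendieck--Messing \cite{Me}, liftings from $W_n$ to $W_{n+1}$ correspond to liftings of the Hodge filtration to a $\Lambda$-stable direct summand in the value of the Dieudonn\'e crystal on $W_{n+1}$. Morita equivalence reduces this to lifting direct summands of free $W_n$-modules, which is always possible.
\end{proof}

A variety is called ruled if it is birational to a product with $\Pa^1$. The following is the theorem of Matsusaka and Mumford \cite{MM}. We recall the argument because we allow algebraic spaces.

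\begin{lemma} \label{lMM}
Let $\Yh$ and $\Yh'$ be smooth proper algebraic spaces with geometrically connected fibres over an excellent discrete valuation ring. Assume that their generic fibres are birational and that the geometric special fibre of $\Yh$ is not ruled. Then their special fibres are birational.
\end{lemma}

\begin{proof}
The special fibre of $\Yh$ defines a divisorial valuation of the common function field. Let $y$ be its centre on $\Yh'$. If $y$ is the generic point of the special fibre, the valuations defined by the two special fibres agree and we are done.

Otherwise $y$ has codimension at least two. Choose an affine \'etale neighbourhood of $y$ with the same residue field. The valuation extends to this regular scheme without change of residue field. By Abhyankar's theorem, cf.\ \cite{Kol} VI.1, a prime divisor whose centre on a regular excellent scheme has codimension at least two is ruled over that centre. This contradicts the hypothesis.
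\end{proof}

We say that $k$ is {\it minimal for} a variety $X$ over $k$ if the following holds. Whenever $\Omega \supset k$ is algebraically closed and $X_{\Omega}$ is birational to a variety defined over an algebraically closed subfield $k_2$ of $\Omega$, we have $k \subset k_2$.

\begin{prop} \label{pmod}
Let $X$ be a smooth projective variety which is not ruled and for which $k$ is minimal. Let $\Yh \to S$ be an algebraic lifting of a variety birational to $X$, with $S$ of finite type over $\Z$. If the geometric generic fibre of $\Yh$ is birational to a variety defined over a subfield $K_0$ of transcendence degree at most $\mu$, then $\trdeg k \le \mu$.
\end{prop}

\begin{proof}
We may assume that $K_0$ is algebraically closed. Put $d = \dim S_{\Q}$. All non-empty fibres of $S$ over $\Z$ have dimension $d$.

Let $V \subset S_{K_0}$ be the closure of the image of the geometric generic point of $S$. It is an irreducible variety of dimension at least $d - \mu$. Let $\Gamma \subset S \times_{\Z} S$ be the closure of the image of $V \times_{K_0} V$, with its reduced structure. Then $\Gamma$ is integral and contains the diagonal. The generic fibre of the first projection $\Gamma \to S$ has dimension at least $\dim V$. By semicontinuity of fibre dimension, every fibre of this projection has dimension at least $d - \mu$.

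At a geometric generic point of $\Gamma$, the two pullbacks of $\Yh$ are birational to the same variety defined over $K_0$. Hence they are birational to each other over a finite extension of the function field of $\Gamma$. Every local ring of $\Gamma$ of residue characteristic $p$ is dominated by an excellent discrete valuation ring of that extension. Lemma \ref{lMM} therefore shows that $\Yh_s$ and $\Yh_{s'}$ are birational whenever $(s,s')$ is a geometric point of $\Gamma$ of characteristic $p$ and $\Yh_s$ is not ruled.

Let $s \in S(k')$ be a point whose fibre is birational to $X_{k'}$. Choose an algebraically closed field $\Omega \supset k'$ and a point $(s,s') \in \Gamma (\Omega)$ such that $k'(s')$ has transcendence degree at least $d - \mu$ over $k'$. Let $k_2$ be the algebraic closure of $\F_p (s')$ in $\Omega$. The variety $\Yh_{s'}$ is defined over $k_2$ and birational to $X_{\Omega}$, so $k \subset k_2$. It follows that
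\[
d \ge \trdeg k_2 = \trdeg k + \trdeg (k_2 / k) \ge \trdeg k + d - \mu \; .
\]
\end{proof}

\section{Quasi-elliptic surfaces and their formal liftings}

In this section and the next one, $p$ is $2$ or $3$. We put $e = 4$ if $p = 2$ and $e = 3$ if $p = 3$, and we set $w = e(p-1)$.

Let $C$ be a smooth projective curve over $k$, let $L$ be a line bundle of degree two on $C$ and let $f$ be a section of $L^w$. Since $p$ divides $w$, the differential $df$ is a well defined section of $L^w \otimes \omega_C$. We call the triple $(C,L,f)$ {\it admissible} if $f$ has only simple zeros and all zeros of $df$ have order at most $4-p$. This is an open condition in families. In characteristic two the zeros of $df$ have even order, so in both cases their order is then exactly $4-p$.

\begin{lemma} \label{lgen}
Let $g \ge 3$, let $k_1$ be an algebraic closure of the function field of the moduli space $M_g \otimes \oF_p$ and let $C$ be the generic curve over $k_1$. Then there is an admissible triple $(C,L,f)$ over $k_1$.
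\end{lemma}

\begin{proof}
We first give one admissible triple of genus $g$. Consider the section $f_0$ of $\Oh_{\Pa^1} (w)$ given by $z^3 + z^2 + z$ if $p = 2$ and by $z^5 - z$ if $p = 3$. Its zeros are simple, including the one at infinity. The differential $df_0$ has one double zero if $p = 2$, and four simple zeros if $p = 3$.

Choose a separable double cover of $\Pa^1$ of genus $g$ whose branch points avoid the zeros of $f_0$ and $df_0$. For $p = 2$ take the Artin--Schreier cover attached to a function with $g+1$ simple poles. In both cases the different has exponent $4-p$ at each ramification point. Hence the pullback of $(\Oh(1), f_0)$ is admissible.

Now let $M$ be a component of the moduli space of curves with level $5$ structure over $\oF_p$ containing this example. Consider the $M$-scheme of pairs formed by an effective divisor $D$ of degree $2w$ and a line bundle class $L$ with $L^w \cong \Oh (D)$. It is finite and flat over the relative symmetric power, because it is a base change of the map $w : \Pic^2 \to \Pic^{2w}$. So it is flat over $M$. Its admissible locus is open and non-empty, and therefore meets the generic fibre.
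\end{proof}

Fix an admissible triple of genus $g \ge 3$ over $k$. Let $V \to C$ be the projective Weierstrass model
\begin{equation} \label{eqW}
y^2 = x^3 + fx \quad (p = 2) \; , \qquad y^2 = x^3 + f \quad (p = 3) \; ,
\end{equation}
where $x$ and $y$ take values in $L^2$ and $L^3$. All its geometric fibres are cuspidal cubics. The smooth locus of any Weierstrass model is a commutative group scheme which acts on the model, \cite{DR} II.2.7. We write $G \to C$ for this group scheme in the case of $V$.

\begin{lemma} \label{lW}
{\bf a} The surface $V$ is normal and has only rational double points.\\
{\bf b} There is an exact sequence of \'etale sheaves on $C$
\[
0 \longrightarrow G \longrightarrow L^{-1} \oplus L^{-e} \stackrel{\phi}{\longrightarrow} L^{-e} \longrightarrow 0 \; , \qquad \phi (u,v) = u^e - v + f v^p \; .
\]
\end{lemma}

\begin{proof}
{\bf a} Trivialize $L$ near a point of $C$ and let $z$ be a local parameter. If $p = 3$, the singular points are the cusps over the zeros of $df$. There we may choose $z$ in the complete local ring such that $f = f(0) + z^2$. After a translation of $x$ the equation becomes $y^2 - z^2 = x^3$, a singularity of type $A_2$.

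If $p = 2$, the singular points are the cusps over the zeros of $f$ and of $df$. Over a zero of $f$ the equation is $y^2 = x(x^2 + z)$, of type $A_1$. At a zero of $df$ we have $f = c^2 + az^2 + bz^3 + O(z^4)$ with $bc \neq 0$. Put $x_1 = x + c$ and $y_1 = y + \sqrt{c}\, (x_1 + \sqrt{a}\, z)$. Then
\[
y_1^2 = x_1^3 + a x_1 z^2 + bc z^3 + \mbox{terms of higher order in } x_1, z \; .
\]
The cubic form on the right has discriminant $(bc)^2 \neq 0$, so the singularity is of type $D_4$.

{\bf b} The map $\phi$ is smooth and surjective, hence surjective on \'etale sheaves. Define
\[
(u,v) = \Big( \frac{y}{x^2+f} , \frac{1}{x^2+f} \Big) \quad (p = 2) \; , \qquad (u,v) = \Big( \frac{x}{y} , \frac{1}{y} \Big) \quad (p = 3) \; .
\]
These functions are regular on $G$ and satisfy $\phi (u,v) = 0$. Since $G$ and $\ker \phi$ are smooth over the reduced base $C$, it suffices to check on geometric fibres that we obtain an isomorphism of groups.

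For $p = 3$ a fibre of $G$ is $\Ga$, with coordinate $\tau$ given by $x + f^{1/3} = \tau^{-2}$ and $y = \tau^{-3}$. Then $(u,v) = (\tau - f^{1/3} \tau^3 , \tau^3)$. This map is additive and has the inverse $\tau = u + f^{1/3} v$ on $\ker \phi$.

For $p = 2$ the coordinate is given by $x = \tau^{-2} + f^{1/2}$ and $y = \tau^{-3} + f^{1/4} \tau^{-2}$. Then $(u,v) = (\tau + f^{1/4} \tau^2 , \tau^4)$, with inverse $\tau = u + f^{1/4} (u^2 + f^{1/2} v)$.
\end{proof}

Since $H^0 (C , L^{-e}) = 0$, part {\bf b} gives
\begin{equation} \label{eqT}
H^1 (C , G) = \ker \big( H^1 (C, L^{-1}) \oplus H^1 (C, L^{-e}) \longrightarrow H^1 (C , L^{-e}) \big) \; .
\end{equation}
The map on the right is a sum of linear and Frobenius-semilinear maps, so it is a homomorphism of vector groups. Let $T$ be its kernel, viewed as an algebraic group. For every algebraically closed $\Omega \supset k$ we have $T(\Omega) = H^1 (C_{\Omega} , G)$, compatibly with the action of $\Aut (\Omega / k)$. Moreover
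\begin{equation} \label{eqdim}
\dim T \ge h^1 (C , L^{-1}) = g+1 \; .
\end{equation}

For $t \in T(k)$ let $P_t$ be the corresponding torsor and let $V_t = P_t \times^G V$ be the twist of $V$ by $P_t$. This algebraic space is isomorphic to $V$ \'etale locally on $C$. Let $X_t$ be its minimal resolution. It is a smooth projective surface with a fibration $\pi : X_t \to C$.

\begin{lemma} \label{linv}
We have $\omega_{X_t} = \pi^* (\omega_C \otimes L)$, $\chi (\Oh_{X_t}) = 2$ and $b_1 (X_t) = 2g$. The plurigenera are $P_m (X_t) = 2gm + 1 - g$ for $m \ge 1$. In particular $X_t$ has Kodaira dimension one, it is not ruled, and $\pi$ is its pluricanonical fibration.
\end{lemma}

\begin{proof}
For $V \to C$ the direct images of the structure sheaf in degrees $0$ and $1$ are $\Oh_C$ and $L^{-1}$, and the relative dualizing sheaf is the pullback of $L$. The group scheme $G$ has no non-trivial characters, since it is reduced with fibres $\Ga$. Hence it acts trivially on these line bundles, and the same formulas hold for $V_t$. They are not affected by the minimal resolution of rational double points.

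This gives the canonical bundle, the plurigenera and the Euler characteristic. It also gives $h^1 (\Oh_{X_t}) = g$, so that $b_1 \le 2g$. Equality holds because $X_t$ maps onto $C$.
\end{proof}

\begin{prop} \label{pformal}
For every $t \in T(k)$ the surface $X_t$ has a formal lifting over a finite extension of $W$.
\end{prop}

\begin{proof}
Lift $C$ to a curve $\Ch$ over $W$ and lift the zeros of $f$ to sections. Multiplication by $w$ on the Picard scheme is finite and flat. Hence, over a finite extension $R$ of $W$, the pair $(L,f)$ lifts to a line bundle $\Lh$ with a section of $\Lh^w$ whose divisor is the sum of these sections. Equation (\ref{eqW}) then defines a Weierstrass model $\Vh \to \Ch$, on which its smooth locus $\Gh$ acts.

The generic fibre of $\Vh$ over $R$ is smooth if $p = 3$ and has singularities of type $A_1$ if $p = 2$. By a theorem of Artin \cite{Ar1}, a flat family of normal surfaces with rational double points over a complete discrete valuation ring admits a simultaneous minimal resolution, in the category of algebraic spaces, after a finite extension of the base. So after enlarging $R$ there is a proper morphism $\Xh \to \Vh$, with $\Xh$ smooth over $R$, which is the minimal resolution on each fibre. Let $\Sigma \subset C$ be the finite set of points below the singularities of $V$. Every morphism $\Xh_n \to \Vh_n$ is an isomorphism over $C \setminus \Sigma$.

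By lemma \ref{ltors} the torsor $P_t$ lifts to compatible $\Gh_n$-torsors. Let $\Vh'_n$ be the corresponding twists of $\Vh_n$. Choose an affine \'etale $C$-scheme $U$ which has exactly one point over each point of $\Sigma$ and over which $P_t$ is trivial. By smoothness, a trivialization lifts compatibly to the \'etale $\Ch_n$-schemes $U_n$ determined by $U$. It identifies $\Vh'_n$ with $\Vh_n$ over $U_n$.

Now consider the modification of $\Vh'_n$ which is given by $\Xh_n$ over $U_n$ and by the identity over $C \setminus \Sigma$. The complement of the diagonal in $U \times_C U$ lies over $C \setminus \Sigma$, so this modification carries an evident descent datum. It descends to a proper algebraic space over $\Vh'_n$ which is smooth over $R_n$ and has special fibre $X_t$. These spaces are compatible for varying $n$.
\end{proof}

\section{The number of moduli}

We keep the notation of section 3. The surfaces $X_t$ really vary with $t$:

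\begin{prop} \label{pfinite}
For any surface $Y$ over $k$ there are only finitely many $t \in T(k)$ such that $X_t$ is birational to $Y$.
\end{prop}

\begin{proof}
Put $K = k(C)$. A birational map between two of the surfaces $X_t$ respects the pluricanonical fibrations. So it covers one of the finitely many automorphisms of $C$, and it induces an isomorphism of the generic fibres, which are regular proper curves. It therefore suffices to show that for a fixed curve $Z$ over $K$ there are only finitely many $t$ with $(V_t)_K \cong Z$.

Such an isomorphism identifies $G_K$ with $\Pic^0_Z$ and the torsor $(P_t)_K$ with $\Pic^1_Z$. So we need two facts: the group $\Aut (G_K)$ is finite, and the map $H^1 (C,G) \to H^1 (K,G)$ has finite kernel.

An automorphism of $G_K$ extends to the regular completion $V_K$ and fixes the origin. After trivializing $L$ over $K$ it has the form
\[
x \longmapsto c^2 x + r \; , \qquad y \longmapsto c^3 y + c^2 s x + h
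\]
with $c,r,s,h \in K$. Note that $f$ is not a $p$-th power in $K$. If $p = 3$, comparing coefficients in (\ref{eqW}) gives $s = h = 0$ and $(c^2 - 1)^3 f = r^3$. Hence $c^2 = 1$ and $r = 0$. If $p = 2$, it gives $r = s^2$, $(c^2 - 1)^2 f = r^2$ and $h^2 = r^3 + fr$. Hence $c = 1$ and $r = s = h = 0$. This proves the first fact.

For a closed point $z$ of $C$ let $\Oh_z$ be the henselian local ring and $K_z$ its fraction field. By the localization sequence, the kernel in the second fact is a quotient of $\bigoplus_z G(K_z) / G(\Oh_z)$. A section of $V$ which passes through a regular point of $V$ lies in $G$. Hence the summands with $z \notin \Sigma$ vanish.

Let $z \in \Sigma$. The minimal resolution of $V$ over $\Oh_z$ is the minimal regular model of its generic fibre, since its canonical bundle is trivial. That fibre has arithmetic genus one, so its automorphisms extend to the model, \cite{Liu} 9.3.13 and 9.3.21. Thus $G(K_z)$ acts by translation on the finite set of components of the closed fibre. Suppose that $a \in G(K_z)$ fixes the component met by the zero section. Then the section $a$ meets this component and no other. It therefore avoids the exceptional curves and lies in $G(\Oh_z)$. So $G(\Oh_z)$ has finite index in $G(K_z)$.
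\end{proof}

In characteristic zero the twisting classes are discrete, and this gives a smaller count. For the facts on surfaces used in the next proof see \cite{BHPV}, chapters V and VI.

\begin{prop} \label{pzero}
Let $Y$ be a smooth projective surface over an algebraically closed field of characteristic zero. Assume that $b_1 (Y) = 2g$ with $g \ge 3$, that $\chi (\Oh_Y) = 2$ and that $P_m (Y) \le 2gm + 1 - g$ for all $m \ge 1$. Then $Y$ is birational to a surface defined over a subfield of transcendence degree at most $3g + 18$.
\end{prop}

\begin{proof}
The irregularity of $Y$ is $g$. An irregular ruled surface has $\chi \le 0$, a surface of Kodaira dimension zero has irregularity at most two, and the plurigenera of a surface of general type grow quadratically. So $Y$ has Kodaira dimension one, and we may assume that it is a minimal elliptic surface over a curve $B$.

As $\chi > 0$, the genus of $B$ equals the irregularity $g$. If the multiple fibres have multiplicities $m_i$, the canonical bundle formula gives
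\[
P_m (Y) = m \Big( 2g + \sum_i \big( 1 - \frac{1}{m_i} \big) \Big) + 1 - g
\]
for sufficiently divisible $m$. Hence there are no multiple fibres.

The Jacobian fibration has an equation $y^2 = x^3 + ax + b$, where $a$ and $b$ are sections of $N^4$ and $N^6$ for a line bundle $N$ of degree $\chi = 2$. The curve $B$, together with the divisors of those among $a,b$ which are non-zero, is defined over an algebraically closed subfield of transcendence degree at most $3g - 3 + 8 + 12$. The bundle $N$ is defined over this field, because a positive power of it is. The sections $a$ and $b$ are determined by their divisors up to scalars, one of which can be removed by an automorphism of $N$. Thus the Jacobian fibration is defined over an algebraically closed field $K_0$ with $\trdeg K_0 \le 3g + 18$.

Let $J \to U$ be its smooth part, where $U \subset B$ is the complement of the discriminant. Since there are no multiple fibres, $Y_U$ is a $J$-torsor. Its class is killed by some integer $r \ge 1$, because $Y$ is projective. So this class comes from $H^1 (U , J[r])$. In characteristic zero, \'etale cohomology with finite coefficients is invariant under extension of algebraically closed ground fields. Hence $Y_U$ is defined over $K_0$ as well.
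\end{proof}

\begin{theorem} \label{tsurf}
Let $p$ be $2$ or $3$, let $g \ge 21$, and assume that $\trdeg k \ge 4g-2$. There is a smooth projective surface $X$ over $k$ of Kodaira dimension one with $b_1 (X) = 2g$ and the following properties.\\
{\bf a} $X$ has a formal lifting over a finite extension of $W$.\\
{\bf b} No smooth projective surface birational to $X$ has an algebraic lifting.
\end{theorem}

\begin{proof}
Take the triple $(C,L,f)$ over $k_1$ from lemma \ref{lgen} and form the group $T$ over $k_1$. We have $\trdeg k_1 = 3g-3$. By (\ref{eqdim}) there is a field-valued point $t$ of $T$ such that $k_1 (t)$ has transcendence degree $g+1$ over $k_1$. An algebraic closure $k_*$ of $k_1 (t)$ has transcendence degree $4g-2$, so it can be embedded into $k$. Let $X$ be the base change of $X_t$ from $k_*$ to $k$. Assertion {\bf a} is proposition \ref{pformal}.

We claim that $k_*$ is minimal for $X_t$. Assume that $(X_t)_{\Omega}$ is birational to a surface defined over an algebraically closed subfield $k_2$ of $\Omega$. For every $\sigma$ in $\Aut (\Omega / k_2)$ the conjugate of $(X_t)_{\Omega}$ by $\sigma$ is birational to $(X_t)_{\Omega}$. Comparing pluricanonical fibrations, we see that $\sigma$ fixes the moduli point of $C$. Hence $k_1 \subset k_2$, and the conjugate surface is $X_{\sigma t}$. By proposition \ref{pfinite}, applied over $\Omega$, the point $t$ has a finite orbit under $\Aut (\Omega / k_2)$. It therefore lies in $T(k_2)$, which proves the claim.

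Now let $\Yh \to S$ be an algebraic lifting of a surface birational to $X$, with $S$ of finite type over $\Z$. The numbers $b_1$, $\chi (\Oh)$ and $P_m$ are birational invariants of smooth projective surfaces. In a smooth proper family the first two are constant and the last one is upper semicontinuous. By lemma \ref{linv}, the geometric generic fibre of $\Yh$ satisfies the hypotheses of proposition \ref{pzero}.

We apply proposition \ref{pmod} to $X_t$ over $k_*$. Its proof only uses that some geometric fibre of $\Yh$ is birational to a base change of $X_t$. We obtain $4g - 2 \le 3g + 18$, which is false for $g \ge 21$.
\end{proof}

\section{Threefolds in every characteristic}

Now $p$ is arbitrary. For abelian schemes, $\Ext^1$ denotes the group of extensions of commutative group schemes in the flat topology. The obstruction in this section comes from the following bound.

\begin{prop} \label{pext}
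Let $R$ be a complete discrete valuation ring of characteristic zero with residue field $k$. If $\Eh$ and $\Eh'$ are elliptic curves over $R$ with supersingular special fibres, then the subgroup of $\Ext^1_R (\Eh , \Eh')$ killed by $p$ has fewer than $p^4$ elements.
\end{prop}

\begin{proof}
Multiplication by $p$ on $\Eh$ yields an exact sequence
\begin{equation} \label{eqext}
0 \to \Hom (\Eh , \Eh') / p \to \Hom (\Eh [p] , \Eh' [p]) \to \Ext^1 (\Eh , \Eh') [p] \to 0 \; .
\end{equation}
By flatness, a homomorphism $\Eh [p] \to \Eh' [p]$ is determined by its effect on the points of the geometric generic fibres. So the middle group embeds into $\Hom (\F_p^2 , \F_p^2)$, which has $p^4$ elements.

Suppose that this embedding is bijective. Then some homomorphism $\Eh [p] \to \Eh' [p]$ is an isomorphism on generic fibres. By \cite{Ta}, Proposition 2, the discriminant ideal of the $p$-torsion of a $p$-divisible group depends only on its height and its dimension. An inclusion of finite flat $R$-algebras of equal rank and equal non-zero discriminant is an equality. Hence $\Eh [p] \cong \Eh' [p]$, and $\End (\Eh' [p])$ is the full matrix ring $M_2 (\F_p)$.

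A non-trivial idempotent now decomposes $\Eh' [p]$ as a product of two group schemes of order $p$. This is impossible, since the special fibre of $\Eh' [p]$ is connected and has a one-dimensional Lie algebra.
\end{proof}

In characteristic $p$ the corresponding group is infinite. Indeed, let $E$ be a supersingular elliptic curve over $k$. The group scheme $E[p]$ has $\alpha_p$ both as a subgroup and as a quotient, so $\Hom (E[p] , E[p])$ contains $\End (\alpha_p) = k$. On the other hand $\End (E) / p$ is finite. By the analogue of (\ref{eqext}) over $k$, the group $\Ext^1_k (E,E)[p]$ is therefore infinite.

Let $\Z [\varphi]$ be the ring of integers of an imaginary quadratic field in which $p$ is inert. By Deuring's theory there is a supersingular curve $E$ over $k$ with an action of $\Z [\varphi]$. Through the second argument, $\Ext^1_k (E,E)[p]$ becomes a vector space over $\Z [\varphi] / p = \F_{p^2}$. Choose two linearly independent elements $t_1$ and $t_2$ and let
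\[
0 \longrightarrow E \times E \longrightarrow A \longrightarrow E \longrightarrow 0
\]
be the extension with class $(t_1 , t_2)$. Then $A$ is an abelian threefold. Its subgroup $E \times E$ contains the elliptic curves
\[
Z_1 = E \times 0 \; , \quad Z_2 = 0 \times E \; , \quad Z_3 = \mbox{the diagonal} \; , \quad Z_4 = \mbox{the graph of } \varphi \; .
\]
Choose points $a_1 , \ldots , a_4$ in four different fibres of $A \to E$. Let $\tilde{A}$ be the blow-up of $A$ along the four disjoint curves $a_i + Z_i$.

\begin{theorem} \label{tthree}
Let $k$ be any algebraically closed field of characteristic $p$, for example $\oF_p$, and let $m \ge 0$. The variety $X = \tilde{A} \times \Pa^m$ has a formal lifting over $W$, but it has no algebraic lifting.
\end{theorem}

\begin{proof}
By lemma \ref{lend} the pair $(E , \varphi)$ lifts to an elliptic curve $\Eh_W$ over $W$ with an endomorphism; here we use that formal elliptic curves are algebraizable. The four subgroups $Z_i$ lift to $\Eh_W \times \Eh_W$. We view $A$ as a torsor under $E \times E$ over the curve $E$. By lemma \ref{ltors} it lifts formally to a torsor under $\Eh_W \times \Eh_W$ over $\Eh_W$. Lift the points $a_i$ to sections. Their orbits under the lifted subgroups are disjoint smooth liftings of the curves $a_i + Z_i$. Blowing them up and taking the product with $\Pa^m$ gives a formal lifting of $X$.

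Suppose that $X$ has an algebraic lifting $\Yh$. We may assume that the base is a complete discrete valuation ring $R$ with algebraically closed residue field. The classes $t_1$ and $t_2$ stay independent under an extension of the algebraically closed field $k$, so we may denote this residue field by $k$ again.

We first recover liftings of $A$ and of the four curves, cf.\ \cite{LS}. The morphism $b : X \to A$ satisfies $Rb_* \Oh_X = \Oh_A$. Hence the sheaves $b_* \Oh_{\Yh_n}$ define compatible flat liftings $\Ah_n$ of $A$, together with morphisms $\Yh_n \to \Ah_n$.

Let $D_i \subset X$ be the preimage of $a_i + Z_i$. The normal bundle of this divisor restricts to $\Oh (-1,0)$ on the fibres $\Pa^1 \times \Pa^m$ of $D_i \to a_i + Z_i$, so it has no cohomology. Therefore $D_i$ lifts uniquely to a relative Cartier divisor on every $\Yh_n$. Taking direct images of structure sheaves as before, we get compatible flat liftings of $a_i + Z_i$ with morphisms to $\Ah_n$. These morphisms are closed immersions, because they are so for $n = 0$.

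Next we show that the system $(\Ah_n)$ is projective. By Chow's lemma the generic fibre of $\Yh$ carries a big line bundle. It extends to the regular space $\Yh$, and its restriction $M$ to $X$ is big by semicontinuity. Write
\[
M = b^* N \otimes \Oh \Big( \sum r_i D_i \Big) \otimes \Oh_{\Pa^m} (r) \; .
\]
For all $j \ge 1$ the space $H^0 (X , M^j)$ embeds into $H^0 (A , N^j) \otimes H^0 (\Pa^m , \Oh (jr))$. Hence $N$ is big, and a big line bundle on an abelian variety is ample.

The bundles $M$, $\Oh (D_i)$ and $\omega_X = \Oh (\sum D_i) \otimes \Oh_{\Pa^m} (-m-1)$ lift compatibly to all $\Yh_n$, and therefore so does $b^* N^{m+1}$. Since $Rb_* \Oh_X = \Oh_A$, the direct images of these liftings are compatible line bundles on the $\Ah_n$ which lift $N^{m+1}$. By Grothendieck's existence theorem, the $\Ah_n$ and the four curves in them come from a smooth projective $R$-scheme $\Ah$ and closed subschemes of it.

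After lifting the origin, $\Ah$ is an abelian scheme, \cite{MFK} Theorem 6.14. Translating the four curves by suitable sections, we obtain elliptic subgroup schemes $\Zh_i \subset \Ah$ which lift the $Z_i$. The sum map $\Zh_1 \times \Zh_2 \to \Ah$ is a closed immersion, because this is true on the special fibre. Its cokernel $\Eh$ is an elliptic curve which lifts $E$.

The maps from $\Zh_3$ and $\Zh_4$ to $\Eh$ vanish on the special fibre, so they vanish by rigidity. Thus $\Zh_3$ and $\Zh_4$ lie in $\Zh_1 \times \Zh_2$. By looking at special fibres again, we see that $\Zh_3$ is the graph of an isomorphism $\Zh_1 \cong \Zh_2 =: \Eh'$ and that $\Zh_4$ is the graph of an endomorphism of $\Eh'$ lifting $\varphi$. So $\Z [\varphi]$ acts on $\Eh'$, and the extension
\[
0 \longrightarrow \Eh' \times \Eh' \longrightarrow \Ah \longrightarrow \Eh \longrightarrow 0
\]
defines classes $\tau_1 , \tau_2$ in $\Ext^1_R (\Eh , \Eh')$ which reduce to $t_1 , t_2$.

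By Poincar\'e's reducibility theorem, some non-zero multiple of the identity of $\Eh$ factors through $\Ah$ on the generic fibre. Homomorphisms of abelian schemes extend from the generic fibre to $R$. Hence $\tau_1$ and $\tau_2$ have finite order, and the $\Z [\varphi]$-module $H$ which they generate is finite. It maps onto $\F_{p^2} t_1 \oplus \F_{p^2} t_2$. We conclude that $|H[p]| = |H/pH| \ge p^4$, contradicting proposition \ref{pext}.
\end{proof}

\begin{rem}
Every truncation $X_n$ of the formal liftings in theorems \ref{tsurf} and \ref{tthree} is projective. Indeed, the obstruction to lifting a line bundle by one step is additive and killed by $p$, so the $p^n$-th power of an ample bundle lifts to $X_n$. Projectivity is lost only in the limit.
\end{rem}

\section{Fundamental groups}

The threefold $\tilde{A}$ is birational to an abelian variety, which does lift algebraically. We now give examples over $\oF_p$ where the obstruction is birational and is also visible on the rigid generic fibre.

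\begin{theorem} \label{tpi}
Let $\ell \equiv 1 \bmod 4$ be a prime such that $p$ is inert in $\Q (\sqrt{\ell})$. There is a smooth proper formal scheme $\eX$ of relative dimension $(\ell + 1)/2$ over $W(\oF_p)$, with connected projective special fibre $X$, such that:\\
{\bf a} The \'etale fundamental group of the rigid generic fibre $\eX_{\C_p}$ is not the profinite completion of a finitely generated group.\\
{\bf b} No smooth projective variety birational to $X$ has an algebraic lifting.
\end{theorem}

Such primes $\ell$ exist for every $p$. For $p \equiv \pm 2 \bmod 5$ we can take $\ell = 5$ and obtain a threefold.

\medskip

\begin{proof}
Let $\zeta$ be a primitive $\ell$-th root of unity. The field $F = \Q (\zeta + \zeta^{-1})$ has even degree $m = (\ell - 1)/2$. Consider the ring
\[
\Lambda = \Z [\zeta] \oplus \Z [\zeta] j \; , \qquad j^2 = -1 \; , \quad j \zeta = \zeta^{-1} j \; ,
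\]
and the quaternion algebra $D = \Lambda \otimes \Q$ over $F$. At the finite places prime to $\ell$ the extension $\Q (\zeta) / F$ is unramified, so $\Lambda$ is an Azumaya algebra there and $D$ splits. At the $m$ real places $D$ is ramified. The total number of ramified places is even, so $D$ also splits at the unique place over $\ell$.

Let $E$ be a supersingular elliptic curve over $\oF_p$. The algebra $B = \End (E) \otimes \Q$ is ramified exactly at $p$ and $\infty$. As $F$ contains $\sqrt{\ell}$, all its local degrees over $p$ are even. Hence $B \otimes F \cong D$, and an embedding of $F$ into $M_m (\Q)$ gives an embedding of $D$ into $M_m (B)$. It follows that $\Lambda$ acts on an abelian variety $A$ isogenous to $E^m$. By lemma \ref{lend}, the variety $A$ lifts formally together with this action.

Let $H \subset \Lambda^*$ be the group of order $4 \ell$ generated by $\zeta$ and $j$. Every finite group acts freely on some connected smooth projective curve over $\oF_p$, see \cite{Se1}. Let $C'$ be such a curve for $H$ and let $g$ be the genus of $C'/H$. Lifting $C'/H$ and then the \'etale cover, we lift $C'$ with its action. The diagonal action of $H$ on $X' = A \times C'$ is free. Put $X = X'/H$ and let $\eX$ be the quotient of the product of the two liftings.

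Let $\varepsilon \in \Q [H]$ be the central idempotent belonging to the simple factor $D$. It is invariant under $h \mapsto h^{-1}$. Fix a prime $\lambda \neq p$. The Lefschetz trace formula gives
\[
H^1 (C' , \Q_{\lambda}) \cong \Q_{\lambda}^2 \oplus \Q_{\lambda} [H]^{2g-2} \; ,
\]
and $\varepsilon$ acts as the identity on $H^1 (A , \Q_{\lambda})$. Hence
\begin{equation} \label{eqpar}
\dim \varepsilon H^1 (X' , \Q_{\lambda}) = 2m + 4m (2g-2) \; .
\end{equation}
On the other hand $D$ is a division algebra of dimension $4m$ over $\Q$. For every finite dimensional $\Q [H]$-module $V$ the dimension of $\varepsilon V$ is therefore divisible by $4m$. By (\ref{eqpar}), the representation of $H$ on $H^1 (X' , \Q_{\lambda})$ cannot be realized over $\Q$.

{\bf a} Our covering gives a surjection $\pi_1 (\eX_{\C_p}) \to H$. Let $\Pi$ be its kernel. The $\lambda$-adic cohomology of the geometric generic fibre of a smooth proper formal scheme is that of its special fibre \cite{Be}. So we have an isomorphism of $H$-modules
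\[
\Hom_{\mathrm{cont}} (\Pi , \Q_{\lambda}) \cong H^1 (X' , \Q_{\lambda}) \; .
\]
If $\pi_1 (\eX_{\C_p})$ were the completion of a finitely generated group, then $\Pi$ would be the completion of a finitely generated normal subgroup $\Gamma$ with quotient $H$. The left hand side would be $\Hom (\Gamma , \Q) \otimes \Q_{\lambda}$, a contradiction.

{\bf b} The fundamental group is a birational invariant of smooth projective varieties. So any smooth projective $Y$ birational to $X$ has an \'etale $H$-cover $Y'$ with $H^1 (Y' , \Q_{\lambda}) \cong H^1 (X' , \Q_{\lambda})$ as $H$-modules. If $Y$ had an algebraic lifting over a complete discrete valuation ring, this cover would lift. By smooth and proper base change, $H^1 (Y' , \Q_{\lambda})$ would be the cohomology of a smooth proper algebraic space with $H$-action in characteristic zero. That space can be defined over a subfield of $\C$, and its singular cohomology would realize the representation over $\Q$.
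\end{proof}

\section{Open questions}

The following cases are not decided by our results.

\medskip

{\bf a} Does every formally liftable surface in characteristic $p \ge 5$ have an algebraic lifting? The count in section 4 works because a fibration in cuspidal cubics has a group of twists of dimension at least $g+1$ even over the generic curve of genus $g$. For $p \ge 5$ there are no such fibrations with smooth total space.

\medskip

{\bf b} Does theorem \ref{tsurf} hold over $\oF_2$ and $\oF_3$? Our argument needs a point with many transcendental coordinates. Over these fields one would want a bound for the torsion among the lifted twisting classes, in the spirit of proposition \ref{pext}.

\medskip

{\bf c} Is there, for every $p$, a formally liftable threefold over $\oF_p$ none of whose smooth projective birational models lifts algebraically? Theorem \ref{tpi} provides one for $p \equiv \pm 2 \bmod 5$.

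\end{document}
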